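# The three-dimensional KP-I equation is well-posed in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KP-I equation on $\mathbb R^3$ is locally well-posed for arbitrary finite-energy data, and globally well-posed below the Gagliardo–Nirenberg threshold. The proof combines the directional smoothing decomposition of Colliander, Kenig and Staffilani with a new trilinear estimate and a decomposition of space into slabs.

## 1. The problem and the result

We study real solutions of
$$\partial_tu+\partial_x^3u-\partial_x^{-1}(\partial_y^2+\partial_z^2)u+\partial_x(u^2)=0,\qquad (x,y,z)\in\mathbb R^3. \tag{1}$$
Write the frequency as $\zeta=(\xi,\eta)$, with $\eta=(\mu,\nu)$, and put
$$v=\eta/\xi,\qquad \omega=\xi^3+|\eta|^2/\xi,\qquad p=(1+\xi^2+|v|^2)^{1/2}.$$
The equation formally conserves $\|u\|_2$ and
$$H(u)=\tfrac12\|u\|_{\dot E}^2-\tfrac13\int u^3,\qquad \|u\|_{\dot E}^2=\|\partial_xu\|_2^2+\|\partial_x^{-1}\nabla_{y,z}u\|_2^2.$$
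The energy space $E$ consists of the real functions with $\|u\|_E=\|p(D)u\|_2<\infty$.

### Previous results

- In two dimensions, Ionescu, Kenig and Tataru [IKT] proved well-posedness in the energy space. Guo–Peng–Wang, Guo–Molinet and Kinoshita–Sanwal–Schippa later lowered the regularity.
- For three-dimensional KP-II, Hadac and Koch–Li developed a low-regularity theory. It relies on a non-resonance property that fails for (1).
- For (1), smooth local solutions come from energy methods (Ukai, Saut). The best low-regularity result I know is due to Herr, Sanwal and Schippa [HSS]. For (1) it requires more than two $x$-derivatives in $L^2$, whereas $E$ provides one.

To my knowledge, well-posedness of (1) in $E$ has remained open, even for small data. This account of the literature is from memory, and the proofs do not depend on it.

### What is new

The auxiliary space $Z_T$ is defined in Section 2. It contains every solution in $L^\infty_T(E\cap H^2)$.

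**Theorem 1.** For every $r>0$ there is $T=T(r)>0$ such that the following hold for all data with $\|u_0\|_E\le r$.

1. Equation (1) has a solution $u\in C([0,T];E)\cap Z_T$ with $u(0)=u_0$. It is unique in $Z_T$.
2. The quantities $\|u\|_2$ and $H(u)$ are conserved.
3. The map $u_0\mapsto u$ is continuous into $C([0,T];E)$. On this ball it is also Lipschitz from $L^2$ to $C([0,T];L^2)$.
4. If moreover $u_0\in H^k$ with $k\in\mathbb N$, then $u\in L^\infty_TH^k$.

Let $C_*$ be the best constant in $\int u^3\le C_*\|u\|_2^{1/2}\|u\|_{\dot E}^{5/2}$, and let $s_*=(6/(5C_*))^2$.

**Corollary 2.** If $\|u_0\|_2\|u_0\|_{\dot E}<s_*$ and $\|u_0\|_2^2H(u_0)<s_*^2/10$, the solution is global and bounded in $E$. In particular this holds whenever $\|u_0\|_2\|u_0\|_{\dot E}$ is small.

Global existence for all data is not expected, since (1) is mass-supercritical.

### Method and credit

The source paper [CKS] treats only planar equations. Its key idea is to split frequency space according to the direction in which waves travel. Where the $x$-velocity is large, smoothing in $x$ recovers a full derivative and is paired with a maximal function estimate. Elsewhere, transverse smoothing recovers half a derivative and is used twice. In [CKS] this second step requires weights and small data.

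I keep the splitting and both smoothing estimates. Two new ingredients replace the weights and the smallness.

- The slopes $v$ of three interacting waves are collinear. Integrating a planar estimate over lines gives a trilinear bound that recovers almost a full derivative (Lemma 5).
- Space can be cut into slabs in which the low-frequency part of the solution is small. Transverse smoothing, used twice, controls the flux through their walls. This costs a small power of the frequency, which the energy estimate can absorb (Proposition 8).

The planar estimate (6) is from [IKT] and is reproved here. I also use Bourgain's spaces and Kato's positive commutator argument. Gluing local estimates by local smoothing appears in work of Staffilani–Tataru. Combining energy estimates with lossy dispersive estimates appears in work of Koch–Tzvetkov and Molinet–Vento. Case 3 of Lemma 7 is modelled on the Ozawa–Tsutsumi bilinear estimate.

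## 2. Spaces and linear estimates

Let $\mathcal L=\partial_t-i\omega(D)$ be the linear part of (1). Equations involving $\mathcal L$ are understood on the Fourier side for $\xi\ne0$. Let $\tilde u$ be the space-time Fourier transform and $\sigma=\tau-\omega(\zeta)$. The *spectrum* of a function is its Fourier support in $\zeta$.

Fix
$$\delta=\tfrac1{100},\qquad b=\tfrac12+2\varepsilon,\qquad b'=\tfrac12-2\varepsilon,$$
where $\varepsilon>0$ is a sufficiently small absolute constant. Implicit constants may depend on $\varepsilon$. At frequency $N\ge1$, the notation $A\lessapprox B$ means $A\lesssim N^{C\varepsilon}B$ with $C$ independent of $\varepsilon$.

Set $\|u\|_{X^s}=\|\langle\sigma\rangle^s\tilde u\|_2$. For $0<T\le1$, let $X^b_T$ be the space of restrictions to $[0,T]$, and let $1_T=1_{[0,T]}(t)$.

We use the following standard facts. Indicators of intervals are uniformly bounded multipliers on $H^s(\mathbb R)$ and $\dot H^s(\mathbb R)$ for $|s|<1/2$. Also, uniformly in $T$,
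$$\|u\|_{X_T^b}\sim\|u(0)\|_2+\|1_T\mathcal Lu\|_{X^{-b'}}, \tag{2}$$
$$\|u\|_{C_TL^2}\lesssim\|u\|_{X_T^b},\qquad \|1_Tu\|_{X^{b'}}\lesssim T^\varepsilon\|u\|_{X_T^b}. \tag{3}$$
After conjugation by the free flow, these are statements about Sobolev spaces in time; see [T, §2.6].

Define
$$\|w\|_{Y_T}=\|\langle D_x\rangle^{-\delta}w\|_{X_T^b},\qquad \|u\|_{Z_T}=\|p(D)u\|_{Y_T},\qquad \|g\|_{G_T}=\|\langle D_x\rangle^{1/4}1_Tg\|_{X^{-b'}}.$$
Since $|\xi|p\lesssim\langle\zeta\rangle^2$ and $H^2$ is an algebra, (2) shows that solutions in $L^\infty_T(E\cap H^2)$ belong to $Z_T$.

For large dyadic $N$, the counterparts of the two regions of [CKS] are
$$\Gamma_N^0=\{N/2\le|\xi|\le2N,\ \ |v|/|\xi|\notin(3/2,2)\},$$
$$\Gamma_N=\{N/2\le|\xi|\le2N,\ \ N/8\le\mu/\xi\le7N,\ \ |\nu/\xi|\le6N\}.$$

**Lemma 3 (directional smoothing).**

(i) If $h$ has spectrum in $\Gamma^0_N$, then $\|h\|_{L^\infty_xL^2_{tyz}}\lessapprox N^{-1}\|h\|_{X^{b'}}$.

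(ii) If $h$ has spectrum in $\Gamma_N$, then $\|h\|_{L^\infty_yL^2_{txz}}\lessapprox N^{-1/2}\|h\|_{X^{b'}}$. If also $|\sigma|\lesssim L$ on the support of $\tilde h$, this norm is $\lesssim(L/N)^{1/2}\|h\|_2$.

(iii) If $h$ and $\chi(y)h$ have spectrum in $\Gamma_N$, then $\|\chi h\|_{X^{b'}}\lesssim(\|\chi\|_\infty+\|\chi'\|_1)\|h\|_{X^{b'}}$.

*Proof.* (i) For fixed $(\tau,\eta)$, the variable $\xi$ ranges over at most four intervals. On them,
$$|\partial_\xi\sigma|=|3\xi^2-|v|^2|\sim d:=N^2+|\eta|^2/N^2.$$
Hence $\int\langle\sigma\rangle^{-2b'}d\xi\lesssim d^{-1}(dN)^{4\varepsilon}\lessapprox N^{-2}$. Apply Cauchy–Schwarz in $\xi$ and Plancherel in the other variables.

(ii) For fixed $(\tau,\xi,\nu)$, the variable $\mu$ ranges over one interval of length $O(N^2)$, on which $|\partial_\mu\sigma|\sim N$. Argue as in (i).

(iii) Let $\mu_*$ minimize $|\sigma|$ on this interval. Then $\langle\sigma\rangle\sim\langle\sigma(\mu_*)\rangle+N|\mu-\mu_*|$. The norm on this fibre is therefore equivalent to
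$$\langle\sigma(\mu_*)\rangle^{b'}\|f\|_{L^2_y}+N^{b'}\|e^{-i\mu_*y}f\|_{\dot H^{b'}_y}.$$
Multiplication by $\chi$ is bounded for both terms, because $\chi$ is a constant plus a superposition of indicators of half-lines. ∎

**Lemma 4.** Let $N>0$ and let $I$ be an interval. If $\tilde u$ is supported in $\{|\xi|\sim N,\ |\sigma|\lesssim L,\ \nu\in I\}$, then $\|u\|_{L^4}\lesssim|I|^{1/4}L^{1/2}\|u\|_2$.

*Proof.* Fix $\nu$ and consider the frequency-localized propagator in $(x,y)$. In its kernel, the $\mu$-integral equals $c_\pm|\xi/t|^{1/2}e^{-i\xi y^2/(4t)}$. The remaining phase has second $\xi$-derivative $t(6\xi+2\nu^2/\xi^3)$, of size $\gtrsim|t|N$. By van der Corput's lemma the kernel is $O(|t|^{-1})$.

The $TT^*$ argument gives an $L^2_{xy}\to L^4_{txy}$ bound, uniformly in $\nu$ and $N$. By Hausdorff–Young in $z$ and Minkowski's inequality, a free solution with data $\phi$ has $L^4$ norm
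$$\lesssim\|\hat\phi\|_{L^{4/3}_\nu L^2_{\xi\mu}}\lesssim|I|^{1/4}\|\phi\|_2.$$
Finally, write $u$ as an integral over $\sigma$ of modulated free solutions and use Cauchy–Schwarz. ∎

## 3. Trilinear estimates

Define
$$\Lambda(u_1,u_2,u_3)=\int_{\sum(\tau_i,\zeta_i)=0}\prod_{i=1}^3|\tilde u_i(\tau_i,\zeta_i)|.$$
This controls $|\int u_1u_2u_3|$. When estimating it we may assume $\tilde u_i\ge0$, and then the two agree up to a constant.

**Lemma 5.** Let $N_i\in2^{\mathbb Z}$ and $L_i\ge1$. Suppose that $\|u_i\|_2=1$ and that $\tilde u_i$ is supported in $\{N_i\le|\xi|<2N_i,\ |\sigma|\le2L_i\}$. Put
$$M=\min N_i,\quad N=\max N_i,\quad L=\max L_i,\quad \mathbf L=(L_1L_2L_3)^{1/2}.$$
Then:

(a) $\Lambda\lesssim\mathbf LN^{-1/2}$;

(b) $\Lambda\lesssim\mathbf L\langle N\rangle(M/L)^{1/4}$;

(c) $\Lambda\lesssim\mathbf LV^{1/2}N^{-1}$ if $u_1$ has spectrum in $\{p\le V\}$.

*Proof.* We may assume that the two largest $N_i$ are at least $N/2$, since otherwise $\Lambda=0$.

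**Coordinates.** Since $\sum\xi_i=0$ and $\sum\xi_iv_i=0$, there is $\theta\in\mathbb R^2$ with
$$v_1-v_2=\xi_3\theta,\qquad v_2-v_3=\xi_1\theta,\qquad v_3-v_1=\xi_2\theta.$$
Put $\Pi=\xi_1\xi_2\xi_3$. Then $\sum\xi_i^3=3\Pi$ and $\sum\xi_i|v_i|^2=-\Pi|\theta|^2$, so
$$\sigma_1+\sigma_2+\sigma_3=\Pi(|\theta|^2-3). \tag{4}$$
Let $g_i(\sigma,\xi,v)=|\xi|\,|\tilde u_i(\sigma+\omega,\xi,\xi v)|$. Then $\|g_i\|_2=\|\tilde u_i\|_2$, and
$$\Lambda=\int|\Pi|\,g_1g_2g_3\,d\sigma_1d\sigma_2\,d\xi_1d\xi_2\,dv_1\,d\theta. \tag{5}$$

**Reduction.** Let $c>0$ be a small constant. We claim that if $N_1=M$ and $|v|\le V$ on the spectrum of $u_1$, then:

(A) $\Lambda\lesssim\mathbf L(MV/L)^{1/2}$;

(B) $\Lambda\lesssim\mathbf LV^{1/2}/N$, provided $V\le N/10$ and $L\le cMN^2$.

Assume these claims. By (4), $|\theta|\lesssim\Theta:=\max(1,(L/(MN^2))^{1/2})$, so the $v_i$ lie within $O(N\Theta)$ of one another. Cut the $v$-plane into squares of side $N\Theta/10$. By Cauchy–Schwarz it suffices to treat one triple of nearby squares. A common translation of the $v_i$ preserves (5).

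For (a) and (b) we may therefore assume $N_1=M$ and take $V=N\Theta/10$. Then (A) gives (b). It also gives (a) when $L>cMN^2$, and (B) gives (a) otherwise.

Part (c) follows from (a) if $V\ge N/10$. If $V<N/10$, then $N_1=M$, and (c) follows from (A) and (B).

**Proof of (A).** We have $|\nu_1|\le2MV$. Cut $u_2$ and $u_3$ into $\nu$-intervals of length $MV$. Each piece of one interacts with $O(1)$ pieces of the other. Put the factor with the largest $L_i$ in $L^2$, apply Lemma 4 to the other two, and sum by Cauchy–Schwarz.

**Proof of (B).** Write $\theta=re$ with $e\in S^1$, and $v_i=s_ie+\rho e^\perp$. The offset $\rho$ is the same for all three $v_i$. For fixed $(e,\rho)$ set $h_i(\sigma,\xi,s)=g_i(\sigma,\xi,se+\rho e^\perp)$. By (4) and (5),
$$\Lambda=\iint\Big(\int h_1h_2h_3\,dm\Big)d\rho\,de,$$
$$dm=|\Pi|\,r\,dr\,ds_1\,d\xi_1d\xi_2\,d\sigma_1d\sigma_2=\tfrac12\,ds_1\,d\xi_1d\xi_2\,d\sigma_1d\sigma_2d\sigma_3.$$
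We first prove the planar estimate
$$\int h_1h_2h_3\,dm\lesssim\mathbf L\prod\|h_i\|_2. \tag{6}$$
Its proof uses only that $\kappa=L/(N_1N_2N_3)$ is small. The integral is cyclically symmetric, so for this step we relabel so that $L_3=L$.

By (4), $|r-\sqrt3|\lesssim\kappa$. Put $k_i=s_i+\sqrt3\xi_i$ and $l_i=s_i-\sqrt3\xi_i$. Then
$$k_1-l_2=(r-\sqrt3)\xi_3,\qquad k_2-l_3=(r-\sqrt3)\xi_1,\qquad k_3-l_1=(r-\sqrt3)\xi_2.$$
Cut the ranges of these three pairs of variables into intervals of lengths $\kappa N_3$, $\kappa N_1$ and $\kappa N_2$, respectively. This splits $h_i$ into pieces $h_i^{\alpha\beta}$, where $\alpha$ indexes $l_i$ and $\beta$ indexes $k_i$. Up to bounded shifts of the indices, only triples $h_1^{\alpha\beta},h_2^{\beta\gamma},h_3^{\gamma\alpha}$ interact. Since $|\operatorname{tr}(A_1A_2A_3)|\le\prod\|A_i\|_{HS}$, it suffices to prove (6) for one triple. Let $S$ be the set where its product is nonzero.

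Changing variables from $r$ to $s_2$ gives
$$\int_Sh_1^2h_2^2\,dm\lesssim N_1N_2\|h_1\|_2^2\|h_2\|_2^2.$$
Next fix $\sigma_1,\sigma_2,\sigma_3,\xi_3,s_3$. The dyadic conditions confine $\xi_1$ to at most four intervals. On them, (4) gives $|\partial_{\xi_1}r|\lesssim\kappa/\min(N_1,N_2)$. Consequently one of
$$k_1=s_3-r\xi_2+\sqrt3\xi_1,\qquad l_2=s_3+r\xi_1-\sqrt3\xi_2$$
has $\xi_1$-derivative $2\sqrt3+O(\kappa)$: the first if $N_2\le N_1$, and the second otherwise. On $S$, both lie in intervals of length $\kappa N_3$. So $\xi_1$ lies in a set of measure $O(\kappa N_3)$, and
$$\int_Sh_3^2\,dm\lesssim L_1L_2\kappa N_3\|h_3\|_2^2.$$
Cauchy–Schwarz now proves (6).

Return to the original labels. Since $r\ge1$, we have $|v_1-v_2|,|v_1-v_3|\ge N/2$. We may therefore restrict $g_2$ and $g_3$ to $|v|\ge2N/5$. Put $\gamma_i(e,\rho)=\|h_i\|_2$ and $d_i(v)=\int g_i^2\,d\sigma d\xi$. Polar coordinates give
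$$\iint\gamma_1^2\gamma_2^2\,d\rho\,de=2\iint\frac{d_1(v_1)d_2(v_2)}{|v_1-v_2|}\,dv_1dv_2\lesssim\frac1N.$$
Moreover, $\gamma_1=0$ unless $|\rho|\le V$, and
$$\iint_{|\rho|\le V}\gamma_3^2\,d\rho\,de=\int d_3(v)\,\big|\{e:|v\cdot e^\perp|\le V\}\big|\,dv\lesssim\frac VN.$$
Thus $\iint\gamma_1\gamma_2\gamma_3\lesssim V^{1/2}/N$. Together with (6), this proves (B). ∎

**Corollary 6.** For dyadic $N\ge1$, let $\Lambda_N$ be the part of $\Lambda$ where $\max\langle\xi_i\rangle\sim N$. Then
$$\Lambda_N\lessapprox N^{-1/2}\prod\|u_i\|_{X^{b'}}. \tag{7}$$
If $u_1$ has spectrum in $\{p\le V\}$, then
$$\Lambda_N\lessapprox V^{1/2}N^{-1}\prod\|u_i\|_{X^{b'}}. \tag{8}$$

*Proof.* Decompose dyadically in $|\xi_i|$ and $\langle\sigma_i\rangle$. When all $|\xi_i|\lesssim1$, bound (b) is summable. Otherwise take the geometric mean of (a) or (c) with (b), giving (b) the weight $32\varepsilon$. This costs $N^{C\varepsilon}$ and gains $(M/L)^{8\varepsilon}$. Since $\mathbf LL^{-8\varepsilon}\le L^{-2\varepsilon}\prod L_i^{b'}$, we can sum over all $L_i$ and all $M\lesssim N$. ∎

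Call a bilinear spatial Fourier multiplier $B(a,w)$ a **remainder** if its symbol is $O(p(\zeta_1))$, where $\zeta_1$ is the frequency of $a$. Since $\frac13+2\delta<\frac12$, duality, (7) and (3) give
$$\|B(a,w)\|_{G_T}\le\|\langle D_x\rangle^{1/3}1_TB(a,w)\|_{X^{-b'}}\lesssim T^\varepsilon\|a\|_{Z_T}\|w\|_{Y_T}. \tag{9}$$
In particular,
$$\|fw\|_{G_T}\lesssim T^\varepsilon\|f\|_{Y_T}\|w\|_{Y_T}. \tag{10}$$

We also need a version of (8) in which the first factor can be cut off sharply in $y$.

**Lemma 7.** Let $N$ be large and $R=N^{1/1000}$. Suppose that $a$ has spectrum in $\{|\xi|\le R,\ |\nu|\le R|\xi|\}$, and that $f,h$ have spectrum in $\Gamma_N$. Then
$$\Lambda(a,f,h)\lessapprox R^{1/2}N^{-1}\|a\|_{H^b_tL^2}\|f\|_{X^{b'}}\|h\|_{X^{b'}}.$$

*Proof.* Localize $a$ to $|\xi|\sim M$ and $\langle\tau\rangle\sim L_1$. Localize $f$ and $h$ to $\langle\sigma\rangle\sim L_2$ and $L_3$. Normalize the pieces in $L^2$, and define $L$ and $\mathbf L$ as before.

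Only $|\mu_1|\lesssim N^2$ contributes. Young's inequality therefore gives the crude bound
$$\Lambda\lesssim(\min L_i)^{1/2}(M^2RN^2)^{1/2}\lesssim\mathbf LN^3(M/L)^{1/4}.$$
By the summation argument of Corollary 6, it suffices to prove $\Lambda\lesssim\mathbf LR^{1/2}/N$. Let $c>0$ be small.

*Case 1: $L_1\ge cMN^2$.* Cut $f$ and $h$ into $\nu$-intervals of length $MR$ and use Lemma 4. This gives $\Lambda\lesssim(MRL_2L_3)^{1/2}$, which suffices.

*Case 2: $L_3\ge cMN^2$, or symmetrically $L_2\ge cMN^2$.* By Bernstein's inequality and Lemma 3(ii),
$$\Lambda\lesssim\|a\|_{L^2_yL^\infty_{txz}}\|f\|_{L^\infty_yL^2_{txz}}\|h\|_2\lesssim(L_1M^2R)^{1/2}(L_2/N)^{1/2}.$$
This suffices because $M\le N$.

*Case 3: $L<cMN^2$.* The frequencies $\xi_2,\xi_3$ have opposite signs, and we may assume $\xi_2>0$. Write $(\tau,\zeta)=(\tau_2,\zeta_2)$ and $(\tau',\zeta')=-(\tau_3,\zeta_3)$. Replace $\mu$ by $\sigma$ as a coordinate:
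$$\mu=\Phi(\xi,\nu,\tau-\sigma),\qquad \Phi(\xi,\nu,s)=(\xi s-\xi^4-\nu^2)^{1/2},\qquad |d\mu|\sim N^{-1}|d\sigma|.$$
Do the same for $\mu'$. In these coordinates $\tilde f$ and $\tilde h$ become functions $f_*,h_*$ with $L^2$ norms $\sim N^{1/2}$, and
$$\Lambda\sim N^{-2}\int\tilde a(\tau'-\tau,\xi'-\xi,\mu'-\mu,\nu'-\nu)\,f_*h_*.$$

The arguments of $\Phi$ at the two points differ by $\sim M$ in $\xi$, by $O(MR)$ in $\nu$, and by $O(cMN^2)$ in $s$. On the segment joining them, $\Phi\sim N^2$ and $|s|\lesssim N^3$. There,
$$-\Phi_{\xi\xi}=\frac{6\xi^2+\Phi_\xi^2}{\Phi}\sim1,\qquad |\Phi_{\xi\nu}|\lesssim N^{-1},\qquad |\Phi_{\xi s}|\lesssim N^{-2}.$$
So for small $c$ and large $N$, the two values of $\Phi_\xi$ differ by $\sim M$.

With the other variables fixed, the map $(\xi,\xi')\mapsto(\xi'-\xi,\mu'-\mu)$ thus has Jacobian of size $\sim M$. It also has bounded multiplicity. Indeed, for fixed $\xi'-\xi$, membership of both points in $\Gamma_N$ confines $\xi$ to $O(1)$ intervals, and $\mu'-\mu$ is strictly monotone on each.

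Cauchy–Schwarz in $(\xi,\xi')$ now gives a factor $M^{-1/2}$. Young's inequality in $(\tau,\nu)$ gives $(L_1MR)^{1/2}$. Cauchy–Schwarz in $\sigma,\sigma'$ gives $(L_2L_3)^{1/2}$. Altogether,
$$\Lambda\lesssim N^{-2}M^{-1/2}(L_1MR)^{1/2}(L_2L_3)^{1/2}N=\mathbf LR^{1/2}/N.\qquad∎$$

## 4. The linear equation with a rough coefficient

Let $\mathcal D=i\,m(D_x)$, where $m$ is real, odd and Lipschitz. The main example is $\mathcal D=\partial_x$. The operator $\langle D_x\rangle^{-1}(a\mathcal Dw)$ is a remainder, so $a\mathcal Dw$ is defined for $a\in Z_T$ and $w\in Y_T$.

**Proposition 8.** Let $B$ be a remainder. There is $c_0>0$ with the following property. Suppose that $a\in Z_T$ and $w\in Y_T$ are real, that $T^\varepsilon\|a\|_{Z_T}\le c_0$, and that
$$\mathcal Lw+a\mathcal Dw=B(a,w)+g.$$
Then
$$\|w\|_{L^\infty_TL^2}+\|w\|_{Y_T}\lesssim\|w(0)\|_2+\|g\|_{G_T}.$$
The constants depend only on the Lipschitz bound for $m$ and the symbol bound for $B$.

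*Proof.* Put
$$A=\|a\|_{Z_T},\qquad \mathcal Y=\|w\|_{Y_T},\qquad \mathcal F=\|g\|_{G_T}+T^\varepsilon A\mathcal Y,\qquad Q^2=\|w(0)\|_2^2+\mathcal F^2+\mathcal F\mathcal Y.$$
It suffices to prove $\|w\|_{L^\infty_TL^2}+\mathcal Y\lesssim Q$. This implies $\mathcal Y\lesssim\|w(0)\|_2+\mathcal F$, and the term $T^\varepsilon A\mathcal Y$ can then be absorbed.

**Step 1: localization and the energy estimate.** Let $q$ be a real even symbol of the form $\psi(\xi/N)$ or $\psi(\xi/N,\eta/N^2)$, with $\psi\in C_c^\infty$ fixed. The symbol of $[a\mathcal D,q(D)]w$ is bounded by
$$C|\xi_2|\,|q(\zeta_2)-q(\zeta_1+\zeta_2)|.$$
Where this is nonzero, $|\xi_2|\lesssim N+|\xi_1|$. If $|\xi_1|\ge N$, it is $O(|\xi_1|)$. Otherwise it is $O(|\xi_1|+|\eta_1|/N)=O(p(\zeta_1))$. So the commutator is a remainder, uniformly in $N$. By (9), $W=q(D)w$ satisfies
$$\mathcal LW+a\mathcal DW=F,\qquad\|F\|_{G_T}\lesssim\mathcal F. \tag{11}$$
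Since $m$ is Lipschitz, also $\|[a,\mathcal D]W\|_{G_T}\lesssim\mathcal F$.

The operator $\mathcal D$ is antisymmetric and commutes with functions of $y$. Hence, for $\phi=1$ and for the weights $\phi(y)$ of Step 4,
$$\int_0^t\!\!\int\phi W\,\mathcal LW=\int_0^t\!\!\int\phi W\big(F-\tfrac12[a,\mathcal D]W\big). \tag{12}$$
Take $\phi=1$ and $q=\psi(\xi/N)$ with $\psi(0)=1$. By density in $X^b$, the left side equals $\frac12\|W(t)\|_2^2-\frac12\|W(0)\|_2^2$. The right side is $O(\mathcal F\mathcal Y)$, because $\delta<1/4$. Letting $N\to\infty$ gives
$$\|w\|_{L^\infty_TL^2}\lesssim Q. \tag{13}$$

**Step 2: decompositions.** Let $P_N$ be smooth even Littlewood–Paley projections to $N/2\le|\xi|\le2N$, and fix a large constant $N_0$. The operator $P_{\le N_0}(a\mathcal Dw)$ is a remainder, so (2) gives $\|P_{\le N_0}w\|_{X^b_T}\lesssim Q$.

Now let $N>N_0$ and $R=N^{1/1000}$. Extend $a$ to a real function on all times with at most twice the norm. Write $a=a^{\rm lo}+a^{\rm hi}$, with spectra in $\{p\le R\}$ and $\{p>R\}$.

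The part of $a$ with $p\sim V$ has $X^b$ norm $O(V^{-1+\delta}A)$. Summing (8) over dyadic $V\gtrsim R$ gives, for $f,h$ with $|\xi|\sim N$,
$$N\Lambda(a^{\rm hi},f,h)\lessapprox R^{-1/3}A\|f\|_{X^{b'}}\|h\|_{X^{b'}}. \tag{14}$$
On the spectrum of $a^{\rm lo}$ we have $|\omega|\le R^3$ and $|\eta|\le R^2$. Therefore
$$\|a^{\rm lo}\|_{H^b_tL^2}\lesssim R^2A,\qquad \|a^{\rm lo}\|_{L^2_xL^\infty_{tyz}}\lesssim\|\widetilde{a^{\rm lo}}\|_{L^1_{\tau\eta}L^2_\xi}\lesssim R^4A. \tag{15}$$

Choose a smooth partition of unity $1=\psi_0+\sum_e\psi_e$ on $\mathbb R^2$, where $e\in\{(\pm1,0),(0,\pm1)\}$. Require that $\psi_0(\vartheta)=0$ for $3/2\le|\vartheta|\le2$, and that $\psi_e$ is supported in $\{1\le|\vartheta|\le3,\ \vartheta\cdot e\ge1/2\}$. Taking $\vartheta=v/|\xi|$ gives
$$P_N=q_0(D)+\sum_eq_e(D).$$

**Step 3: the region of $x$-smoothing.** We estimate $1_Tq_0(D)(a\mathcal Dw)$ in $X^{-b'}$. The part with $|\xi_1|\ge N/4$ is a remainder.

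Test the rest against $h$ with spectrum in $\Gamma_N^0$ and $\|h\|_{X^{b'}}=1$. The result is $O(N\Lambda(a,w',h))$, where $w'$ is the part of $1_Tw$ with $N/4\le|\xi|\le4N$. By (14) and (3), the contribution of $a^{\rm hi}$ is $\lessapprox R^{-1/3}N^\delta\mathcal F$.

For $a^{\rm lo}$, pair the maximal function estimate in (15) with Lemma 3(i), as in [CKS]:
$$N\Lambda(a^{\rm lo},w',h)\lessapprox R^4A\|w'\|_2\lesssim R^4AT^{1/2}Q\lesssim R^4Q.$$
By (2),
$$\|q_0(D)w\|_{X^b_T}\lessapprox(R^4+N^\delta R^{-1/3})Q. \tag{16}$$

**Step 4: the flux through a wall.** By rotation it remains to treat $e=(1,0)$. Let $W=q_e(D)w$, which satisfies (11). Its spectrum lies in $\Gamma_N\cap\{N/4\le\mu/\xi\le6N\}$. It therefore stays in $\Gamma_N$ under shifts of $\mu$ by $O(N^{1/2})$.

Fix a Schwartz function $\varphi\ge0$ with $\int\varphi=1$ and $\operatorname{supp}\hat\varphi\subset[-1,1]$. Put $\varphi_N(y)=N^{1/2}\varphi(N^{1/2}y)$. We claim that
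$$\sup_{y_0}\ N\int_0^T\!\!\int\varphi_N(y-y_0)W^2\lesssim Q^2. \tag{17}$$

Let $\phi(y)=\int_{-\infty}^{y-y_0}\varphi_N$, and let $\mathsf V=\partial_x^{-1}\partial_y$, which has symbol $\mu/\xi$. The spectrum of $W$ is compact and avoids $\xi=0$, so we may integrate by parts:
$$\tfrac12\Big[\int\phi W^2\Big]_0^T+\int_0^T\!\!\int\phi'\,W\,\mathsf VW=\int_0^T\!\!\int\phi W\,\mathcal LW.$$
The boundary term is $O(Q^2)$ by (13). The right side is $O(N^{\delta-1/4}\mathcal Y\mathcal F)=O(Q^2)$ by (12) and Lemma 3(iii).

Let $S$ have symbol $(\mu/\xi-N/16)^{1/2}$ on $\Gamma_N$. This symbol is $O(N^{1/2})$, and its $\mu$-derivative is $O(N^{-3/2})$. Since $\|\mu\widehat{\phi'}\|_1\lesssim N$, we get $\|[S,\phi']W\|_2\lesssim N^{-1/2}\|W\|_2$. Hence, at each time,
$$\int\phi'W\,\mathsf VW-\frac N{16}\int\phi'W^2=\int\phi'(SW)^2+\langle[S,\phi']W,SW\rangle\ge-C\|W\|_2^2.$$
This proves (17).

**Step 5: slabs.** Let $d(y)$ be the square of the $H^b_tL^2_{xz}$ norm of $a^{\rm lo}$ at fixed $y$. By (15) and Bernstein's inequality,
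$$\int d\lesssim R^4A^2,\qquad\|d\|_\infty\lesssim R^2\int d.$$
Divide $\mathbb R$ into $\lceil R^6\rceil$ consecutive intervals $I_j$ of equal $d$-mass. (If $d=0$, use the single interval $\mathbb R$.) Each interval has length $\gtrsim R^{-8}$.

Let $I_j^*$ be the union of $I_j$ and its neighbours, and let $\chi_j=1_{I_j}*\varphi_N$. Then $\sum\chi_j=1$, and
$$\|1_{I_j^*}a^{\rm lo}\|_{H^b_tL^2}\lesssim R^{-1}A,\qquad \chi_j\lesssim N^{-1}\ \text{ outside }I_j^*. \tag{18}$$
Also, $|\chi_j'|$ is at most the sum of two translates of $\varphi_N$, and $\|\chi_j''\|_\infty\lesssim N$.

The function $W_j=\chi_jW$ belongs to $X^b_T$, because $\omega$ is bounded on $\Gamma_N$. It solves
$$\mathcal LW_j=\chi_jF+\partial_x^{-1}(\chi_j''W)-2\mathsf V(\chi_j'W)-a^{\rm hi}\mathcal DW_j-a^{\rm lo}\mathcal DW_j.$$
Multiply by $1_T$ and test against $h$ with $\|h\|_{X^{b'}}=1$. We may assume that the spectrum of $h$ lies in $\operatorname{supp}q_e$ enlarged by $N^{1/2}$ in $\mu$. The five terms contribute as follows.

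1. The first contributes $O(\mathcal F)$, by (11) and Lemma 3(iii).
2. The second contributes $O(Q)$, by (13).
3. For the third we use transverse smoothing twice. By (17) and Lemma 3(ii), it contributes at most
$$2\,\big\||\chi_j'|^{1/2}1_TW\big\|_2\,\big\||\chi_j'|^{1/2}\mathsf Vh\big\|_2\lessapprox N^{-1/2}Q\cdot N^{1/2}=Q.$$
4. The fourth contributes $\lessapprox R^{-1/3}T^\varepsilon A\|W_j\|_{X^b_T}$, by (14).
5. For the fifth, write
$$a^{\rm lo}\mathcal DW_j=(1_{I_j^*}a^{\rm lo})\mathcal DW_j+(1_{\mathbb R\setminus I_j^*}\chi_ja^{\rm lo})\mathcal DW.$$
Multiplication by a function of $y$ preserves the spectral condition of Lemma 7. By that lemma, (15) and (18), the contribution is
$$\lessapprox R^{-1/2}T^\varepsilon A\|W_j\|_{X^b_T}+R^{5/2}N^{-1+\delta}\mathcal F.$$

By (2),
$$\|W_j\|_{X^b_T}\lessapprox Q+R^{-1/3}T^\varepsilon A\|W_j\|_{X^b_T}.$$
Choose $\varepsilon$ so small that every loss $N^{C\varepsilon}$ above is at most $R^{1/6}$. Then choose $c_0$ small enough to absorb the last term. Summing over $j$ gives
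$$\|q_e(D)w\|_{X^b_T}\lessapprox R^6Q. \tag{19}$$

**Step 6: summation.** Since $N^\delta=R^{10}$, estimates (16) and (19) give
$$N^{-\delta}\|P_Nw\|_{X^b_T}\lesssim R^{-1/6}Q.$$
This is summable over dyadic $N$, so $\mathcal Y\lesssim Q$. ∎

## 5. Proof of Theorem 1 and Corollary 2

The set $\{\xi^2+|v|^2\le\lambda^2\}$ has measure $\sim\lambda^5$. By Bernstein's inequality, the corresponding dyadic piece of $u$ has $L^3$ norm $\lesssim\lambda^{5/6}\min(\|u\|_2,\lambda^{-1}\|u\|_{\dot E})$. Summing gives
$$\|u\|_3\lesssim\|u\|_2^{1/6}\|u\|_{\dot E}^{5/6}. \tag{20}$$
In particular $C_*<\infty$.

**Uniqueness and $L^2$ dependence.** If $u,u'\in Z_T$ solve (1), then $w=u-u'$ solves
$$\mathcal Lw+a\partial_xw=-(\partial_xa)w,\qquad a=u+u'.$$
The right side is a remainder. Applying Proposition 8 on finitely many short intervals gives
$$\|u-u'\|_{C_TL^2}\le C(\|u\|_{Z_T},\|u'\|_{Z_T})\,\|u(0)-u'(0)\|_2. \tag{21}$$

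**Approximate solutions.** Let $K_n=k(D_x/n)$, where $k\in C_c^\infty$ is even, $0\le k\le1$, and $k=1$ on $[-1,1]$. Consider
$$\mathcal Lf+\partial_x\mathcal N(f)=0,\qquad \mathcal N(f)=K_n\big((K_nf)^2\big),\qquad f(0)=u_0.$$
By (2), (3) and (7), Picard iteration converges in $X^b_T$ for a time depending only on $n$ and $\|u_0\|_2$.

On the support of the three cutoffs,
$$|\xi_1+\xi_2|\,p(\zeta_1+\zeta_2)\lesssim_n p(\zeta_1)+p(\zeta_2). \tag{22}$$
The same estimates therefore keep $p(D)f$ in $X_T^b$, for a time depending only on $n$ and $\|u_0\|_2$. The weight $\langle\zeta\rangle^k$ propagates in the same way when $u_0\in H^k$. Since $K_nf\in C_TH^1$, we have $\langle f,\partial_x\mathcal N(f)\rangle=0$. So $\|f\|_2$ is conserved, and $f$ is global.

The quantity $H_n(f)=\frac12\|f\|_{\dot E}^2-\frac13\int(K_nf)^3$ is also conserved. To verify this, let $S_\lambda$ be the projection to $\{p\le\lambda\}$, and let $f_\lambda=S_\lambda f$. Then
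$$\frac d{dt}H_n(f_\lambda)=\big\langle(p(D)^2-1)f_\lambda-S_\lambda\mathcal N(f_\lambda),\ \partial_x(\mathcal N(f_\lambda)-\mathcal N(f))\big\rangle.$$
Integrate in time and let $\lambda\to\infty$. The first term tends to zero by (7) and (22), since $p(D)f_\lambda\to p(D)f$ in $X^b_T$. The second tends to zero since $K_nf_\lambda\to K_nf$ in $C_TH^1\subset C_TL^4$.

Put $u_n=K_nf$ and $\mathcal D_n=\partial_xK_n^2$. Then
$$\mathcal Lu_n+\mathcal D_n(u_n^2)=0,\qquad\|u_n(t)\|_2\le\|u_0\|_2,\qquad H(u_n(t))\le H_n(u_0). \tag{23}$$

**Uniform bounds.** The four functions that make up the energy norm satisfy the following equations:
$$\begin{aligned}
w&=u_n: &\mathcal Lw+\mathcal D_n(u_nw)&=0,\\
w&=\partial_xu_n: &\mathcal Lw+2\mathcal D_n(u_nw)&=0,\\
w&=\partial_x^{-1}\partial_yu_n\ \text{ or }\ \partial_x^{-1}\partial_zu_n: &\mathcal Lw+2K_n^2(u_n\partial_xw)&=0.
\end{aligned}$$
The functions $\xi k^2(\xi/n)$ are uniformly Lipschitz. So each equation has the form $\mathcal Lw+a\mathcal D_nw=B(a,w)$, with $a=u_n$ or $2u_n$ and with $B$ a remainder uniformly in $n$. Proposition 8 gives
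$$\|u_n\|_{L^\infty_TE}+\|u_n\|_{Z_T}\lesssim r \tag{24}$$
as long as $T^\varepsilon\|u_n\|_{Z_T}$ is sufficiently small.

By (2), $\|u_n\|_{Z_T}$ is uniformly equivalent to
$$\|\langle D_x\rangle^{-\delta}p(D)u_n(0)\|_2+\|1_T\langle D_x\rangle^{-\delta}p(D)\mathcal Lu_n\|_{X^{-b'}}.$$
This expression is at most $r$ at $T=0$. It is continuous in $T$, by density and the uniform boundedness of time cutoffs on $X^{-b'}$. A continuity argument therefore proves (24) for all $n$, with $T=c(1+r)^{-1/\varepsilon}$.

**Convergence.** For $n'>n$, the difference $w=u_n-u_{n'}$ solves
$$\mathcal Lw+\mathcal D_{n'}\big((u_n+u_{n'})w\big)=2(K_{n'}^2-K_n^2)\big((\partial_xu_n)u_n\big).$$
The right side has spectrum in $|\xi|\ge n$. By (9), its $G_T$ norm is $O(n^{-1/12}r^2)$. Proposition 8 shows that $(u_n)$ is Cauchy in $C_TL^2$.

The limit $u$ solves (1), since $u_n^2\to u^2$ in $C_TL^1$. It satisfies (24) by weak compactness. By (20), the convergence also holds in $C_TL^3$. Thus (23) gives
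$$\|u(t)\|_2\le\|u_0\|_2,\qquad H(u(t))\le H(u_0).$$

**Conservation.** The equation and the spaces are invariant under time translation and under $(t,x,y,z)\mapsto-(t,x,y,z)$. So we may repeat the construction forwards and backwards from any $u(t_0)$, for a time $T_1$ independent of $t_0\in[0,T]$. By uniqueness, $H(u(t))\le H(u(t_0))$ whenever $t,t_0\in[0,T]$ and $|t-t_0|\le T_1$. Exchanging $t$ and $t_0$ gives equality. The same argument applies to $\|u\|_2$.

**Continuity.** The solution is continuous in $L^2$ and bounded in $E$. Hence it is weakly continuous in $E$ and, by (20), continuous in $L^3$. The conservation laws then make $\|u(t)\|_E$ continuous, so $u\in C_TE$.

Suppose $u_0^j\to u_0$ in $E$, with solutions $u^j$, and let $t_j\to t$. By (21), (24) and (20), $u^j(t_j)\to u(t)$ in $L^2\cap L^3$ and weakly in $E$. The conservation laws give convergence of the $E$ norms, so the convergence is strong in $E$. By compactness of $[0,T]$, $u^j\to u$ in $C_TE$.

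**Higher regularity.** Let $u_0\in H^k$ and $w=\partial^\alpha u_n$, with $1\le l=|\alpha|\le k$. Then
$$\mathcal Lw+2\mathcal D_n(u_nw)=g.$$
If $l=1$, then $g=0$, and Proposition 8 bounds $\nabla u_n$ in $Y_T\cap L^\infty_TL^2$.

If $l\ge2$, then $g$ is a linear combination of terms $K_n^2(\partial^\beta u_n\,\partial^\gamma u_n)$ with $|\beta|+|\gamma|=l+1$ and $1\le|\beta|,|\gamma|\le l$. Apply Proposition 8 and (10), and sum over $|\alpha|=l$. A factor of order $l$ is always paired with a factor of order one. Such terms are absorbed on subintervals whose length is independent of $n$. All other terms are bounded by induction on $l$. Thus $u_n$ is bounded in $L^\infty_TH^k$, and so is $u$. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** Assume $u_0\ne0$, and let $s(t)=\|u_0\|_2\|u(t)\|_{\dot E}$. The conservation laws give
$$\tfrac12s(t)^2-\tfrac{C_*}3s(t)^{5/2}\le\|u_0\|_2^2H(u_0)<s_*^2/10.$$
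The left side equals $s_*^2/10$ when $s(t)=s_*$. Since $s$ is continuous and $s(0)<s_*$, we have $s(t)<s_*$ throughout the lifespan. The $E$ norm therefore stays bounded, and Theorem 1 can be iterated indefinitely in both time directions. ∎
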